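\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\mb}{\overline m}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}

\title{The critical Casimir force in Ising films:\\ the case of dimension five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the force between the two walls of a nearest-neighbor Ising film of thickness $L$, at the bulk critical temperature, in every dimension $d\geq5$. With plus spins on one wall, and plus, minus or free boundary conditions on the other, the force per unit area is asymptotic to $-4\mathcal C L^{-4}$, $16\,\mathcal C L^{-4}$ and $\mathcal C L^{-4}$ respectively, with the \emph{same} constant $\mathcal C>0$. More generally, on the high temperature side of the critical window, the scaling functions of the force are those predicted by Landau theory. They are given by the first integrals of solutions to an ordinary differential equation which \emph{blow up} at the walls. The proof uses neither a small parameter nor the lace expansion.
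\end{abstract}

\section{Introduction}

Fisher and de Gennes \cite{FdG} predicted in 1978 that a critical medium confined between two walls exerts on them a force which decays only like a power of their distance. We study this \emph{critical Casimir force} for the nearest-neighbor Ising model on $\Z^d$, with Boltzmann weight
$$\exp\Big(\beta\sum_{e}\sigma_e\Big),\qquad \sigma_e=\sigma_x\sigma_y\ \text{ for a bond } e=xy .$$
We assume throughout that $d\geq5$ and $\beta\leq\beta_c$, where $\beta_c$ is the critical inverse temperature.

Consider the model in $\{1,\dots,L-1\}\times\{1,\dots,N\}^{d-1}$, with free lateral sides, with $\sigma=+1$ on the wall $\{x_1=0\}$ and with $\sigma=\omega$ on the wall $\{x_1=L\}$. Here $\omega\in\{+,-,0\}$, and $\omega=0$ means that the second wall is free. Let $Z_\omega$ be the partition function, set $p_\omega(\beta,L)=\lim_{N\to\infty}N^{1-d}\log Z_\omega$, and let $p(\beta)$ be the bulk pressure. The force per unit area is
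$$F_\omega(\beta,L)=p_\omega(\beta,L+1)-p_\omega(\beta,L)-p(\beta).$$
It is negative when the walls attract each other.

\subsection{Main results: Films and the force between their walls}

\begin{theorem}\label{t1}
For every $d\geq5$ there exists $\mathcal C>0$ such that, as $L\to\infty$,
$$L^4F_+(\beta_c,L)\to-4\,\mathcal C,\qquad L^4F_-(\beta_c,L)\to16\,\mathcal C,\qquad L^4F_0(\beta_c,L)\to\mathcal C .$$
\end{theorem}

To describe the dependence on temperature, we introduce, for $a,b,\lambda>0$ and $\theta\geq0$, the equation
$$-au''+V'(u)=0\ \text{ on }(0,\ell),\qquad V(u)=\tfrac12b\theta u^2+\tfrac14\lambda u^4 ,$$
with $u(0)=+\infty$, and with $u(\ell)=+\infty$, $-\infty$ or $0$ according to $\omega$. The \emph{discrepancy} $\xi=\frac a2u'^2-V(u)$ is constant along a solution. Its value $\xi_\omega(\ell)$ is given by separation of variables: $\xi_+(\ell)=-V(u_0)$ and $\xi_0(\ell)=\xi_-(2\ell)$, where $u_0>0$ and $\xi_-(\ell)>0$ are determined by
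\begin{equation}\label{xi}
\sqrt{2a}\int_{u_0}^\infty\frac{du}{\sqrt{V(u)-V(u_0)}}=\ell,\qquad \sqrt{2a}\int_0^\infty\frac{du}{\sqrt{V(u)+\xi_-(\ell)}}=\ell .
\end{equation}

\begin{theorem}\label{t2}
For every $d\geq5$ there exist $a,b,\lambda>0$ such that, for all $\theta\geq0$ and $\omega\in\{+,-,0\}$,
$$\lim_{L\to\infty}L^4F_\omega\big(\beta_c-\theta L^{-2},L\big)=\xi_\omega(1).$$
\end{theorem}

Theorem \ref{t1} is the case $\theta=0$, with $\mathcal C=\mathbb K^4a^2/\lambda$ and $\mathbb K=\int_0^\infty(1+s^4)^{-1/2}ds$. The constants are bulk quantities: $a$ is fixed by the critical two-point function (Lemma \ref{green}), and $b,\lambda$ by the magnetization in a uniform field (Lemma \ref{layered}). We also obtain the cost of forcing an interface into a critical film.

\begin{corollary}\label{c1}
We have $p_+(\beta_c,L)-p_-(\beta_c,L)\sim\frac{20}3\,\mathcal CL^{-3}$ as $L\to\infty$.
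\end{corollary}

\medskip\noindent{\bf Comments on the results.}
For the Ising model, the force has been computed in two dimensions, where the transfer matrix can be diagonalized \cite{ES,AM}. In higher dimensions, the exact results surveyed in \cite{DD} concern the Gaussian and spherical models, or take the Landau functional as their starting point. The latter is the case of the work of Krech \cite{Kr}, who computed the three scaling functions of Theorem \ref{t2} and the ratios $-4:16:1$. Landau theory is expected to be exact above four dimensions. For a short-range Ising film in dimension $d\geq3$, however, we know of no earlier proof of the asymptotics of the force, or of its order of magnitude.

Much is known about the bulk when $d\geq5$. Mean-field exponents go back to Aizenman \cite{Ai} and Aizenman and Fern\'andez \cite{AF}. Duminil-Copin and Panis \cite{DP} found the order of the two-point function, van Engelenburg, Garban, Panis and Severo \cite{EGPS} that of the magnetization induced by a plus boundary, and Panis \cite{Pa1} the amplitude of the susceptibility. The force raises further difficulties:
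\begin{itemize}
\item It is not a Gaussian effect. Gaussian fluctuations produce a force of order $L^{-d}$, whereas ours is of order $L^{-4}$ and \emph{inversely} proportional to the quartic coupling $\lambda$.
\item Each wall has a free energy of order one per unit area, from which a term of order $L^{-3}$ has to be extracted.
\item Opposite walls create fields of both signs, for which the usual graphical expansions have signed weights.
\end{itemize}

Our proof relies on the bounds of \cite{DP,EGPS}, on the mixing property of random currents of Aizenman and Duminil-Copin \cite{ADC} in the form given in \cite{Pa1}, and on the inequality of Ding, Song and Sun \cite{DSS}. The use of mixing and of the finiteness of $\sum_x\av{\sigma_0\sigma_x}^2$ to turn a bound into an amplitude comes from \cite{Pa1}. In Appendix B we compute a force as a discrepancy, as is done in \cite{Kr}, and by Bethuel and Smets \cite{BS} for fronts of reaction-diffusion equations with degenerate wells. There, too, the even and the odd blow-up solutions give attraction and repulsion.

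We leave open the side $\beta>\beta_c$ of the critical window, the film with two free walls, and the dimensions $3$ and $4$.

\subsection{Weak fields and the Landau equation}

We need couplings and fields which vary in space, that is, weights $\exp(\sum_e\beta_e\sigma_e+\sum_xh_x\sigma_x)$. We write $m(x)=\av{\sigma_x}$, $|x|$ for the maximum norm, and $B_r(x)$ for the corresponding ball, with $B_r=B_r(0)$.

\begin{definition}
A sequence of such models on $\Z^d$, indexed by $n$, is \emph{weak} if for some $C_0$
$$0\leq\beta_c-\beta_e\leq C_0n^{-2},\qquad|h_x|\leq C_0n^{-3},\qquad\operatorname{diam}\operatorname{supp}h\leq C_0n .$$
It has \emph{profile} $(f,\kappa)$ if moreover $\operatorname{supp}h\subset B_{C_0n}$ and, for almost every $\by\in\R^d$, we have $n^3h_x\to f(\by)$ and $n^2(\beta_c-\beta_e)\to\kappa(\by)$ whenever $x/n\to\by$ and $e/n\to\by$.
\end{definition}

No condition is placed on the sign of $h$.

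\begin{proposition}\label{landau}
There exist $a,b,\lambda>0$, depending only on $d$, with the following property. Along every weak sequence with profile $(f,\kappa)$ we have $n\,m(x_n)\to u(\bx)$ whenever $x_n/n\to\bx$, where $u$ is the unique solution vanishing at infinity of
\begin{equation}\label{GL}
-a\Delta u+b\kappa u+\lambda u^3=f\quad\text{in }\R^d .
\end{equation}
\end{proposition}

The proof starts from an exact formula which expresses the nonlinear part of $m$ as a sum over paths of a local term. That term is the product of an odd and an even observable. Mixing shows that the odd one is proportional to $m$. To show that the even one is proportional to $m^2$, we add a field which cancels the magnetization locally, and prove that the even observable then vanishes as well.

\subsection{Soft walls, screening and the force law}

A field is \emph{layered} if it depends on $x_1$ only. Let $h\geq0$ be a layered field carried by finitely many layers. A \emph{right wall} $W$, located to the right of these layers, is either a layered field of constant sign carried by finitely many layers, or a \emph{cut}, that is, the removal of the bonds between two consecutive layers.

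Let $P_M$ be the pressure per unit area of the slab $\{|x_1|\leq M\}$ with free boundary. We normalize the field terms as $e^{h_x\sigma_x-|h_x|}$, so that infinite fields are allowed. We write $\infty_0$ for the field which freezes the layer $\{x_1=0\}$ to $+1$. The \emph{interaction} of $h$ and $W$ is
\begin{equation}\label{defI}
I(h,W)=\lim_{M\to\infty}\big[P_M(h,W)-P_M(h)-P_M(W)+P_M(0)\big].
\end{equation}
We call a wall \emph{soft} if it is a field of order $n^{-3}$ on a number of layers of order $n$. Proposition \ref{landau} gives the interaction of soft walls.

\begin{proposition}\label{soft}
Let $\theta\geq0$, $k,w,\ell>0$ and $\beta=\beta_c-\theta n^{-2}$. Let $h$ equal $kn^{-3}$ on $wn+O(1)$ consecutive layers and $0$ elsewhere. Let $W$, at distance $\ell n+O(1)$ from them, be $\omega$ times a field of the same kind if $\omega=\pm$, and a cut if $\omega=0$. Then $n^3I(h,W)$ has a limit $\mathcal I_\omega^{k,w}(\ell)$, and
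$$\lim_{k\to\infty}\mathcal I^{k,w}_\omega(\ell)=-\int_\ell^\infty\xi_\omega(s)\,ds .$$
\end{proposition}

To return to frozen walls we hide them inside soft ones. This is possible because a positive field screens every boundary condition, including the minus one.

\begin{proposition}\label{screen}
Let $r\geq\zeta\geq1$. If two models with couplings in $[0,\beta_c]$ and arbitrary fields coincide in $B_r(x)$, and if $h\geq\zeta^{-3}$ there, then their magnetizations at $x$ differ by at most $C\zeta^{-1}e^{-cr/\zeta}$.
\end{proposition}

For the truncated two-point function in a uniform positive field, decay on this length scale was proved by Panis \cite{Pa2}. From Proposition \ref{screen} we deduce

\begin{proposition}\label{sandwich}
Let $r\geq2\zeta\geq2$, and let $W$ be a right wall located in $\{x_1>r+1\}$. Then
$$|I(\zeta^{-3}\one_{[-2r,0]},W)|\leq|I(\infty_0,W)|\leq|I(\zeta^{-3}\one_{[-r,r]},W)|+Cr^{-3}e^{-cr/\zeta}.$$
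\end{proposition}

Theorem \ref{t2} follows from Propositions \ref{soft} and \ref{sandwich} and from the monotonicity of the force in $L$.

\medskip
Section \ref{s2} collects correlation inequalities, and Section \ref{s3} contains the expansion along a path. Proposition \ref{landau} is proved in Section \ref{s4}, Proposition \ref{screen} in Section \ref{s5}, and Propositions \ref{soft} and \ref{sandwich} in Section \ref{s6}. The main results are derived in Section \ref{s7}. Two appendices deal with the critical two-point function and with the limiting differential equation. Constants $c,C>0$ depend only on $d$ unless stated otherwise.

\section{Remarks on correlation inequalities}\label{s2}

\subsection{The split lattice}

We reduce all degrees to at most three, by a device going back to Fisher \cite{Fi}. Replace each site $x$ by a tree made of a chain of \emph{nodes} $(x,0),\dots,(x,2d)$ and of $2d$ further nodes, the \emph{ports}, attached respectively to $(x,1),\dots,(x,2d)$. The $2d$ bonds at $x$ are attached to the $2d$ ports. Each port $v$ also carries a dangling \emph{ghost edge}, whose other end has spin $+1$.

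The weight $t_e$ is $1$ for a tree edge, $\tanh\beta_e$ for a bond, and $\tau_v=\tanh(h_x/2d)$ for a ghost edge. We put $\tau_v=0$ if $v$ is not a port. The Boltzmann weight $\prod_e(1+t_e\sigma_e)$ then defines the original model. Every node has at most three edges. The \emph{root} $(x,0)$, which we identify with $x$, has only one. The position of a node is that of its site.

A \emph{system} consists of a subgraph $H$ of the split lattice, in which ports keep their ghost edges, of couplings $0\leq\beta_e\leq\beta_c$, and of a field $h$. For finite $H$, let $Z(H)$ be the average of the Boltzmann weight over all spin configurations. We write $\av\cdot_H$ and $m_H$ for expectations and magnetizations. A subscript $0$ means that the field is switched off, and a subscript $c$ that in addition all $\beta_e$ equal $\beta_c$.

\subsection{Known estimates}

We use freely the inequalities of Griffiths and FKG, Ginibre's inequality $|\av{\sigma_A}_h|\leq\av{\sigma_A}_{|h|}$, and Lebowitz's inequality \cite{Le}
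\begin{equation}\label{leb}
0\leq\av{\sigma_x\sigma_y;\sigma_z\sigma_w}_0\leq\av{\sigma_x\sigma_z}_0\av{\sigma_y\sigma_w}_0+\av{\sigma_x\sigma_w}_0\av{\sigma_y\sigma_z}_0 .
\end{equation}
Correlation inequalities extend to $t_e=1$ by continuity. Let $G_\beta(x)=\av{\sigma_0\sigma_x}_\beta$ and $G=G_{\beta_c}$. By \cite{DP},
\begin{equation}\label{G}
c(1+|x|)^{2-d}\leq G(x),\qquad G_\beta(x)\leq C(1+|x|)^{2-d}e^{-c|x|\sqrt{\beta_c-\beta}}\quad(\beta\leq\beta_c).
\end{equation}
Theorem 1.1 of \cite{DSS} states that, in any ferromagnet, $\av{\sigma_x}_{g+h}-\av{\sigma_x}_{g-h}\leq2\av{\sigma_x}_h$ for all fields $g$ and $h\geq0$. Consequently, in every system,
\begin{equation}\label{dss}
0\leq\av{\sigma_x;\sigma_y}_H\leq\av{\sigma_x\sigma_y}_{H,0}\leq G(x-y),\qquad |m_H|\leq\mb:=G*|h| .
\end{equation}
Note that $|h|\leq\mb$, and that the values of $\mb$ at neighboring sites are comparable.

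By \cite{EGPS}, the critical magnetization at the center of $B_r$ with plus boundary conditions is at most $C/r$. Together with \cite{DSS} and the monotone coupling of boundary conditions, this gives
\begin{equation}\label{loc}
\begin{gathered}\text{if two systems coincide within distance $r$ of a set $A$ of nodes,}\\ \text{then their values of $\av{\sigma_A}$ differ by at most $C|A|/r$.}\end{gathered}
\end{equation}
In particular, every system has a unique infinite volume limit.

Finally, let $\mathbf P^{0y}$ be the infinite volume limit of the law on sets $\eta$ of bonds of $\Z^d$ with odd degree exactly at $0$ and $y$, with weights $(\tanh\beta_c)^{|\eta|}$. It is the law of the odd part of a random current. The mixing property \cite[Theorem 6.4]{ADC}, \cite[Section 2]{Pa1} yields the following. For every function $\Phi$ of finitely many bonds, $\mathbf E^{0y}\Phi$ has a limit $\Phi_\infty$ as $y\to\infty$. Moreover, given $\eps>0$, for $N$ large enough
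\begin{equation}\label{mix}
\mathbf E^{0y}\big|\mathbf E^{0y}[\Phi\mid\text{the bonds not contained in }B_N]-\Phi_\infty\big|\leq\eps\qquad\text{for all }y\notin B_N .
\end{equation}

\subsection{Fields of arbitrary sign}

Set $D_H(x,y)=\av{\sigma_x\sigma_y}_H-\av{\sigma_x\sigma_y}_{H,0}$ and $M=\sup\mb$.

\begin{lemma}\label{replica}
In every system the following holds.

i) We have $\av{\sigma_x;\sigma_y}_{|h|}\leq\av{\sigma_x;\sigma_y}_h$ and $|D_H(x,y)|\leq C\mb(x)\mb(y)$.

ii) Assume that $M\leq c$ and that the nodes $x,y$ belong to the same site. Deleting a finite set $A$ of other nodes changes $m_H(x)$ by at most $CM\sum_{w\in A}G(x-w)$, and $D_H(x,y)$ by at most $CM^2\sum_{w\in A}G(x-w)$.
\end{lemma}

\begin{proof}
We use the four replica method of \cite{Le,EM}. Let $g=h$ or $g=0$. Take independent copies $\sigma^1,\sigma^2$ with field $|h|$ and $\sigma^3,\sigma^4$ with field $g$, and set
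\begin{equation}\label{XYST}
\begin{aligned}X&=\sigma^1+\sigma^2+\sigma^3+\sigma^4,&Y&=\sigma^1+\sigma^2-\sigma^3-\sigma^4,\\ S&=\sigma^1-\sigma^2+\sigma^3-\sigma^4,&T&=-\sigma^1+\sigma^2+\sigma^3-\sigma^4.\end{aligned}
\end{equation}
The interaction is ferromagnetic in each of these variables, and the field term is $\frac12(|h|+g)X+\frac12(|h|-g)Y$. At a single node, the uniform law is invariant under a change of sign of any two of the variables, and $XYST\geq0$. Its moments are therefore nonnegative. Expanding the exponential, we see that every monomial in $X,Y,S,T$ has nonnegative expectation.

Let $U^\pm$ be the sum and the difference of the cumulants of $\sigma$ in the fields $|h|$ and $g$. Then
$$\av{X_xY_y}=2U^-(x,y)+4U^+(x)U^-(y),\qquad\av{S_xT_y}=-2U^-(x,y).$$
Hence $-C\mb(x)\mb(y)\leq U^-(x,y)\leq0$, which proves i). Next,
\begin{align*}\av{X_xS_yS_z}&=2U^+(x,y,z)+4U^+(x)U^+(y,z),\\ \av{Y_xS_yT_z}&=-2U^+(x,y,z)-4U^-(x)U^-(y,z),\end{align*}
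and exchanging $X$ with $Y$ gives similar formulas for $U^-(x,y,z)$. By \eqref{dss}, it follows that $|U^\pm(x,y,z)|\leq CMG(y-z)$. Therefore
\begin{align*}
\av{X_xY_zS_yS_w}&=2U^-(x,y,z,w)+2\av{X_xY_z}U^+(y,w)+O(M^2G(y-w)),\\
\av{X_xX_zS_yT_w}&=-2U^-(x,y,z,w)-2\av{X_xX_z}U^-(y,w)+O(M^2G(y-w)).
\end{align*}
Here $\av{X_xY_z}\leq CM^2$, $\av{X_xX_z}\leq C(G(x-z)+M^2)$ and $|U^-(y,w)|\leq C\min(M^2,G(y-w))$. Thus $|U^-(x,y,z,w)|\leq CM^2(G(x-z)+G(y-w))$.

Let now $e=zw$ be an edge, and let $x,y$ be as in ii). Expanding the covariances in cumulants, and using both choices of $g$, we obtain
$$|\av{\sigma_x;\sigma_e}_h|\leq CMG(x-w),\qquad|\av{\sigma_x\sigma_y;\sigma_e}_h-\av{\sigma_x\sigma_y;\sigma_e}_0|\leq CM^2G(x-w).$$
We disconnect $A$ by removing edges one at a time, using
$$\av\Phi_H-\av\Phi_{H-e}=\frac{t_e\av{\Phi;\sigma_e}_{H-e}}{1+t_e\av{\sigma_e}_{H-e}} .$$
In zero field the denominator is at least $1$, and by i) the field changes it by at most $CM^2$. This proves ii).
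\end{proof}

\section{Expanding along a path}\label{s3}

What follows is a version of the backbone expansion of \cite{Ai,AF}. Let $H$ be finite. We call $(H,v)$ a \emph{state} if $v$ has at most two edges in $H$, ghost edge included. Let $v',v''$ be their other ends and $t',t''$ their weights, a missing edge having weight $0$. Set $r=r(H,v)=Z(H-v)/Z(H)$. Summing over $\sigma_v$ we find, for $\Phi$ independent of $\sigma_v$,
\begin{equation}\label{step}
\frac1r=1+t't''\av{\sigma_{v'}\sigma_{v''}}_{H-v},\qquad\frac1r\av{\sigma_v\Phi}_H=t'\av{\sigma_{v'}\Phi}_{H-v}+t''\av{\sigma_{v''}\Phi}_{H-v}.
\end{equation}
If $v'$ is a node, then $(H-v,v')$ is again a state, so that \eqref{step} can be iterated.

Let $(H,x)$ be a state, and let $\gamma$ be a self-avoiding path of $|\gamma|\geq0$ edges starting at $x$. \emph{Its last node is always denoted by $v$.} Let $H-\gamma$ be obtained by deleting all nodes of $\gamma$, and $H_\gamma$ by deleting all of them except $v$. With $t^\gamma=\prod_{e\in\gamma}t_e$, set
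$$\rho(\gamma)=t^\gamma Z(H-\gamma)/Z(H),\qquad\rho'(\gamma)=t^\gamma Z(H_\gamma)/Z(H).$$
The weights $\rho'$ are multiplicative under concatenation, the second path being weighted in $H_\gamma$. If $h\geq0$, Griffiths' inequalities show that $\rho\leq\rho'\leq2\rho$, and that the ratios of partition functions are nonincreasing in the couplings and in the field. In zero field, \eqref{step} gives $\sum_{\gamma:x\to v}\rho'(\gamma)=\av{\sigma_x\sigma_v}_H$. Therefore, in zero field,
\begin{equation}\label{chain}
\sum_{\gamma:\,x\to w_1\to\cdots\to w_j\to v}\rho'(\gamma)\leq G(x-w_1)G(w_1-w_2)\cdots G(w_j-v).
\end{equation}

We now compare a system with a \emph{reference system} on the same graph, with weights $t^\circ$ and zero field. Quantities in the reference system carry the superscript $\circ$. Set
$$\vartheta(\gamma)=\frac1{r(H_\gamma,v)}-\frac1{r^\circ(H_\gamma,v)},\qquad\Psi(\gamma)=\vartheta(\gamma)\,m_{H_\gamma}(v)+\sum_{v'}(t^\circ_{vv'}-t_{vv'})\,m_{H-\gamma}(v'),$$
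where $v'$ runs over the nodes adjacent to $v$ in $H_\gamma$.

\begin{lemma}\label{ident}
With sums over paths starting at $x$, we have
\begin{equation}\label{id1}
m_H(x)=\sum_\gamma\rho^\circ(\gamma)\big[\tau_v-\Psi(\gamma)\big].
\end{equation}
If the two systems have the same couplings and $y\neq x$, then
\begin{equation}\label{id2}
D_H(x,y)=\sum_{\gamma\not\ni y}\rho^\circ(\gamma)\big[\tau_v\,m_{H-\gamma}(y)-\vartheta(\gamma)\av{\sigma_v\sigma_y}_{H_\gamma}\big].
\end{equation}
\end{lemma}

\begin{proof}
For $\Phi=1$, \eqref{step} reads
$$m_{H_\gamma}(v)=r^\circ\sum_{v'}t^\circ_{vv'}m_{H-\gamma}(v')+r^\circ\big[\tau_v-\Psi(\gamma)\big].$$
Iteration gives \eqref{id1}. For \eqref{id2}, take $\Phi=\sigma_y$ and stop the iteration when the path reaches $y$. The stopped paths contribute $\av{\sigma_x\sigma_y}_{H,0}$.
\end{proof}

When the couplings agree, $\vartheta(\gamma)$ equals $\tau_vt'm_{H-\gamma}(v')$ if $v$ is a port, and $t't''D_{H-\gamma}(v',v'')$ otherwise. By \eqref{dss} we have $D(v',v'')\leq m(v')m(v'')$. Hence Lemma \ref{replica} yields, in both cases,
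\begin{equation}\label{theta}
|\vartheta(\gamma)|\leq C\mb(v)^2,\qquad\vartheta(\gamma)\leq C\mb(v)\,|m_{H-\gamma}(v')| .
\end{equation}
The identities \eqref{id1} and \eqref{id2} remain true in infinite volume when $h$ has finite support. Indeed, the brackets are then $O(G(v))$ and $G*G$ is finite. Moreover, by \eqref{chain}, the paths from $x$ to a given $v$ which leave $B_R$ have total weight $O(R^{3-d})$, uniformly in the volume.

\begin{lemma}\label{domin}
Consider a model on $\Z^d$ with $0\leq\beta_e\leq\beta_c$ and with $h\geq0$ of finite support. If $A$ is a set of sites of odd cardinality, then $\av{\sigma_A}_h\leq\sum_yh_y\av{\sigma_A\sigma_y}_0+|A|^3M^3$.
\end{lemma}

\begin{proof}
Expand $\prod_e(1+t_e\sigma_e)$ in finite volume. In the edge sets which contribute to $\av{\sigma_A}$, the roots in $A$ have degree $1$ and all other nodes have degree $0$ or $2$. The components which meet $A$ thus form a family $\Gamma$ of disjoint paths, an odd number of which end with a ghost edge. The weight of $\Gamma$ is $t^\Gamma Z(H-\Gamma)/Z(H)$.

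If there is a single ghost edge, at the port $v$, we bound the ratio by its value in zero field, and obtain a total of at most $\tau_v\av{\sigma_A\sigma_v}_0$. Otherwise we select three points of $A$ whose paths end with a ghost edge. The sum over the other paths is a correlation, hence at most $1$. The three remaining sums, performed in turn, are magnetizations, hence at most $M$ each.
\end{proof}

\section{Refined asymptotics in weak fields}\label{s4}

In this section we work along a weak sequence, and constants may depend on $C_0$. By \eqref{G},
$$\mb\leq C/n,\qquad G*\mb^{\,3}\leq C/n .$$
We write $m_0=m(0)$ for the magnetization in the full lattice. Any sequence of translates of a weak sequence is weak, so the origin plays no special role.

We call \emph{test sequence} the one with critical couplings and $h=\eps_0n^{-3}\one_{B_n}$. By \eqref{id1} and \eqref{theta} it satisfies $nm_0\geq c\eps_0-C\eps_0^3$, and we fix $\eps_0$ so that this is positive.

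\subsection{Odd observables}

\begin{lemma}\label{odd}
Let $H$ be the split lattice with finitely many nodes deleted, and let $\Phi$ be an odd function of finitely many spins. Then $c_H(\Phi)=\lim_{y\to\infty}\av{\Phi\sigma_y}_{H,c}/G(y)$ exists, and along every weak sequence
$$\av\Phi_H=c_H(\Phi)\,m_0+o(1/n).$$
\end{lemma}

\begin{proof}
Setting $h=0$ and $\beta_e=\beta_c$ in a fixed box changes expectations by $O(n^{-2})$, so we may do this whenever convenient. Sum over the spins in a box containing the deleted nodes and the support of $\Phi$. This gives
$$\av\Phi_H=\av{\Phi_1}/\av{\Phi_2},\qquad\av{\Phi\sigma_y}_{H,c}=\av{\Phi_1\sigma_y}_c/\av{\Phi_2}_c ,$$
where $\Phi_1$ is odd and $\Phi_2>0$ is even, both being local functions on $\Z^d$. Since $\av{\Phi_2}\to\av{\Phi_2}_c$ by \eqref{loc}, it suffices to treat the full lattice.

By linearity we may assume that $\Phi=\sigma_0\prod_{e\in E}\sigma_e$ for a finite set $E$ of bonds. With $t=\tanh\beta_c$, let $\widetilde\Phi(\eta)=t^{|E\setminus\eta|-|E\cap\eta|}$. Since $\sigma_e(1+t\sigma_e)=t+\sigma_e$, we have $\av{\Phi\sigma_y}_c=G(y)\,\mathbf E^{0y}\widetilde\Phi$. Hence the limit $c(\Phi)=\widetilde\Phi_\infty$ exists.

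Fix $\eps>0$, let $B=B_N$ be as in \eqref{mix}, and put $\Phi^*=\Phi-c(\Phi)\sigma_0$. Let $\av\cdot_B$ denote the critical model in $B$ with free boundary, and $\av\cdot^{\rm out}$ the model with the bonds of $B$ removed. Then
\begin{equation}\label{inout}
\av{\Phi^*}=\frac1{\mathcal Z}\sum_{A\subset B,\ |A|\text{ odd}}\av{\sigma_A}^{\rm out}\av{\Phi^*\sigma_A}_B,\qquad\mathcal Z=\sum_{A\subset B}\av{\sigma_A}^{\rm out}\av{\sigma_A}_B ,
\end{equation}
and $\mathcal Z$ tends to its critical value $\mathcal Z_c\geq1$.

Under $\mathbf P^{0y}$ with $y\notin B$, let $A$ be the set of sites of $B$ which meet an odd number of bonds of $\eta$ leaving $B$. The probability of a given $A$ is $\av{\sigma_A\sigma_y}_c^{\rm out}\av{\sigma_0\sigma_A}_B/(\mathcal Z_cG(y))$. The conditional expectation of $\widetilde\Phi$ given $A$ is $\av{\Phi\sigma_A}_B/\av{\sigma_0\sigma_A}_B$. Thus \eqref{mix} implies
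$$\sum_A\av{\sigma_A\sigma_y}^{\rm out}_c\,|\av{\Phi^*\sigma_A}_B|\leq\eps\,\mathcal Z_c\,G(y).$$
By the inequalities of Ginibre and Griffiths and by Lemma \ref{domin},
$$|\av{\sigma_A}^{\rm out}|\leq\sum_{y\notin B}|h_y|\av{\sigma_A\sigma_y}_c^{\rm out}+O(n^{-3}).$$
Inserting this into \eqref{inout}, we get $|\av{\Phi^*}|\leq C\eps/n+o(1/n)$. As $\eps$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Even observables}

\begin{lemma}\label{even}
Let $H$ be as in Lemma \ref{odd}, let $(H,x)$ be a state and let $y\neq x$. There exists $c_H(x,y)\geq0$ such that along every weak sequence
$$D_H(x,y)=c_H(x,y)\,m_0^2+o(n^{-2}).$$
\end{lemma}

\begin{proof}
Fix $R$ large, so that $x,y\in B_R$. The constants below do not depend on $R$.

\smallskip\noindent{\it Step 1: cancelling the magnetization.}
Let $\nu$ be the multiple of $\one_{B_{2N}\setminus B_N}$ with $G*\nu(0)=1$, and put $\sigma(\nu)=\sum_z\nu_z\sigma_z$. By \eqref{G}, $G*\nu\leq C$. By Lemma \ref{odd} we can choose $N=N(R)$ such that
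$$|\av{\sigma_w\sigma(\nu)}_{H',c}-c_{H'}(\sigma_w)|\leq1/R$$
for every $H'$ obtained from $H$ by deleting nodes in $B_{2R}$, and every node $w$ of $H'$ in $B_{R+1}$.

We mark with a tilde the quantities computed in the field $\widetilde h=h-m_0\nu$. For $n$ large, the function $g=G*|\widetilde h|$ satisfies $g\leq C/n$ and $G*g^3\leq C/n$. Taylor's formula gives
$$\widetilde m_{H'}(w)=m_{H'}(w)-m_0\av{\sigma_w\sigma(\nu)}_{H',c}+o(1/n).$$
By Lemma \ref{odd}, this is at most $C/(Rn)$ in absolute value for $n$ large. Lemma \ref{replica} then shows that, for every path $\gamma$ and every remaining node $w$ in $B_{R+1}$,
\begin{equation}\label{small}
|\widetilde m_{H-\gamma}(w)|+|\widetilde m_{H_\gamma}(w)|\leq\frac Cn\,\delta(\gamma),\qquad\delta(\gamma):=\frac1R+\sum_{z\in\gamma\setminus B_{2R}}G(z).
\end{equation}

\noindent{\it Step 2: we have $|\widetilde D_H(x,y)|\leq C/(Rn^2)$ for $n$ large.}
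The upper bound follows from $\widetilde D_H(x,y)\leq\widetilde m_H(x)\widetilde m_H(y)$. For the lower bound we apply \eqref{id2} in the field $\widetilde h$, and write
$$\av{\sigma_v\sigma_y}_{H_\gamma}=\widetilde m_{H_\gamma}(v)\,\widetilde m_{H_\gamma}(y)+\av{\sigma_v;\sigma_y}_{H_\gamma}.$$
The covariance lies between $0$ and $G(v-y)$, so that for this term only an \emph{upper} bound on $\vartheta$ is needed. From \eqref{theta} and \eqref{small},
$$-\widetilde D_H(x,y)\leq\frac Cn\sum_\gamma\rho^\circ(\gamma)\big(|\widetilde h_v|+g(v)^3\big)\delta(\gamma)+\frac C{n^2}\sum_\gamma\rho^\circ(\gamma)\,G(v-y)\big(\delta(\gamma)+\one_{v\notin B_R}\big).$$
Since $d\geq5$, we have $\sum_{|z|>R}G(z)^2\leq C/R$. This bounds the contribution of the indicator function. Together with \eqref{chain}, it also gives
$$\sum_\gamma\rho^\circ(\gamma)\,\varphi(v)\,\delta(\gamma)\leq\frac CR\sup(G*\varphi)\qquad\text{for every }\varphi\geq0 .$$
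We apply this to $\varphi=|\widetilde h|+g^3$ and to $\varphi=G(\cdot-y)$, and the claim follows.

\smallskip\noindent{\it Step 3: conclusion.}
By Taylor's formula,
$$\widetilde D_H(x,y)=D_H(x,y)-m_0\av{\sigma_x\sigma_y;\sigma(\nu)}_H+\tfrac12m_0^2\av{\sigma_x\sigma_y;\sigma(\nu);\sigma(\nu)}_H+O(n^{-3}).$$
By Lemma \ref{odd}, the first cumulant is a constant times $m_0$, up to $o(1/n)$. The second one converges to its critical value. Hence there is a number $c_R$, independent of the weak sequence, such that
$$\limsup_n\,n^2|D_H(x,y)-c_Rm_0^2|\leq C/R .$$
Applying this to the test sequence, we see that $c_R$ converges as $R\to\infty$. The limit is nonnegative by Griffiths' inequality.
\end{proof}

When the nodes involved lie in $B_1$, the test sequence, \eqref{dss} and Lemma \ref{replica} show that $c_H(\sigma_x)$ and $c_H(x,y)$ are bounded uniformly in $H$.

\subsection{Proof of Proposition \ref{landau}}

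We apply \eqref{id1} in the full lattice $H$, with the critical system as reference. Let $z$ be the site of $v$. If $v$ is a port, then $r^\circ=1$ and $\sum_{\gamma:x\to v}\rho^\circ(\gamma)=G(x-z)$. Thus
\begin{equation}\label{main}
m(x)=G*h\,(x)-\sum_\gamma\rho^\circ(\gamma)\Psi(\gamma)+o(1/n).
\end{equation}

\noindent{\it Step 1: localizing $\Psi$.}
If $v$ is a port with a remaining neighbor $v'$, then
$$\Psi(\gamma)=\big(t^\circ_{vv'}-t_{vv'}+\tau_vt_{vv'}m_{H_\gamma}(v)\big)\,m_{H-\gamma}(v').$$
If $v$ is not a port and has two remaining neighbors, then
$$\Psi(\gamma)=\big(D_{H-\gamma}(v',v'')-E(\gamma)\big)m_{H_\gamma}(v),\qquad E(\gamma)=\int_0^1\sum_e(\beta_c-\beta_e)\av{\sigma_{v'}\sigma_{v''};\sigma_e}_{H-\gamma,s}\,ds .$$
Here $\av\cdot_s$ has zero field and couplings $(1-s)\beta_e+s\beta_c$. In the other cases $\Psi(\gamma)=0$. By \eqref{leb}, the term of $E(\gamma)$ indexed by $e$ is at most $Cn^{-2}G(e-z)^2$. Hence
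\begin{equation}\label{dom}
|\Psi(\gamma)|\leq C\big(\mb(z)^3+n^{-2}\mb(z)\big)\leq Cn^{-3}(1+|z|/n)^{2-d}.
\end{equation}
Let $\gamma_R$ be the set of nodes of $\gamma$ in $B_R(z)$, with $v$ marked. Define $\Psi_R(\gamma)$ like $\Psi(\gamma)$, deleting only nodes of $\gamma_R$. We compare the factors $m$ and $D$ by Lemma \ref{replica}, and the factor $E$ by \eqref{loc} and dominated convergence. This gives
\begin{equation}\label{cutR}
|\Psi(\gamma)-\Psi_R(\gamma)|\leq Cn^{-3}\Big(\eps_R+\sum_{w\in\gamma\setminus B_R(z)}G(w-z)\Big),\qquad\eps_R\to0\text{ as }R\to\infty .
\end{equation}
By Lemmas \ref{odd} and \ref{even}, for almost every $\by$ and for $z/n\to\by$,
\begin{equation}\label{expand}
\Psi_R(\gamma)=\phi_1(\gamma_R)\,n^{-2}\kappa(\by)\,m(z)+\phi_3(\gamma_R)\,m(z)^3+o(n^{-3}).
\end{equation}
The functions $\phi_1$ and $\phi_3\geq0$ are translation invariant, independent of the weak sequence, and bounded uniformly in $R$. The error is uniform in $\gamma$, since $\gamma_R$ takes finitely many values.

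\smallskip\noindent{\it Step 2: averaging over the path.}
By \eqref{chain} and \eqref{G}, the sum of \eqref{cutR} over the paths from $x$ to $v$, with weights $\rho^\circ$, is at most
$$Cn^{-3}\Big(\eps_RG(x-z)+\sum_{|w-z|>R}G(x-w)G(w-z)^2\Big)\leq Cn^{-3}\Big(\eps_R+\frac1R\Big)G(x-z).$$
We claim that, for $i=1,3$, the quantity
\begin{equation}\label{tip}
G(x-z)^{-1}\sum_{\gamma:x\to v}\rho^\circ(\gamma)\phi_i(\gamma_R)
\end{equation}
converges as $|x-z|\to\infty$.

Indeed, a configuration of law $\mathbf P^{zx}$ lifts uniquely, and locally, to an edge set of the split lattice with odd degree exactly at $x$ and $v$. The probability that the component of $v$ is the path $\gamma$ equals $\rho^\circ(\gamma)/G(x-z)$. These events partition the event that $v$ has degree one. On that event, follow the path from $v$ until it leaves $B_{R'}(z)$. This determines $\gamma_R$, unless the path comes back to $B_R(z)$. By \eqref{chain} and \eqref{G}, a return has probability at most $C_R(R')^{3-d}$ for $x$ far away. So \eqref{tip} is approximated uniformly by expectations of local functions under $\mathbf P^{zx}$, and these converge. The claim follows.

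Let $b_R$ and $\lambda_R$ be the sums of these limits, for $i=1$ and $i=3$, over the $4d+1$ nodes $v$ of a site. They are bounded. We fix a sequence $R\to\infty$ along which $b_R\to b\in\R$ and $\lambda_R\to\lambda\geq0$.

\smallskip\noindent{\it Step 3: the limiting equation.}
Set $u_n(\by)=n\,m(\lfloor n\by\rfloor)$, so that $|u_n(\by)|\leq C(1+|\by|)^{2-d}$. By Lemma \ref{green}, $n^{d-2}G(\lfloor n\,\cdot\rfloor)$ converges in $L^1_{\rm loc}$ to the Green function $\Gamma_a$ of $-a\Delta$. We insert \eqref{expand} and Step 2 into \eqref{main}, and let first $n$ and then $R$ tend to infinity. The bound \eqref{dom} justifies dominated convergence, since $|\by|^{4-2d}$ is integrable at infinity. For $x_n/n\to\bx$ we obtain
$$n\,m(x_n)=\int_{\R^d}\Gamma_a(\bx-\by)\big(f-b\kappa u_n-\lambda u_n^3\big)(\by)\,d\by+o(1).$$
Along a subsequence, the expression in parentheses converges weakly-$*$ in $L^\infty$. Then $n\,m(x_n)$ converges to a limit $u(\bx)$, for every $\bx$. In particular $u_n\to u$ pointwise. Therefore $u$ solves \eqref{GL} and vanishes at infinity.

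\smallskip\noindent{\it Step 4: the constants are positive.}
Switch off the field outside $B_{sn}(x_n)$. By \eqref{loc} and \eqref{dss} we get $|u|\leq C(s^{-1}+s^2\|f\|_\infty)$ for all $s>0$, with $C$ depending only on $d$. Hence
\begin{equation}\label{third}
|u|\leq C\|f\|_\infty^{1/3}.
\end{equation}
If $\lambda$ were zero, then for $\kappa=0$ the solution $u$ would be linear in $f$, contradicting \eqref{third}.

Next take $f\geq0$ not identically zero, and $\kappa\equiv\theta$. By \eqref{dss} and \eqref{G} we have $0\leq u\leq C\|f\|_\infty/\theta$. If $b\leq0$, then $-a\Delta u+\lambda u^3\geq f$, which is impossible for $\theta$ large.

Thus $b,\lambda>0$. The maximum principle now shows that the solution of \eqref{GL} is unique, and so the whole sequence converges. \qed

\section{Screening}\label{s5}

This section is devoted to the proof of Proposition \ref{screen}. We may assume that $x=0$ and that $r$ is an integer. By the Markov property and the FKG inequality, it suffices to compare the two systems in $B_r$ whose field on the outer layer is $+\infty$ and $-\infty$. We label them by $+$ and $-$.

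For a state $(H,v)$, where $H$ is any subgraph, set $q(H,v)=m_H^+(v)-m_H^-(v)\geq0$. Let $Q(z)$ be the maximum of $q(H,v)$ over all states with $v$ in the site $z$. By \eqref{loc},
\begin{equation}\label{Q0}
Q(z)\leq C/(r-|z|).
\end{equation}
In this section, path weights are computed in the system $+$ unless stated otherwise.

\begin{lemma}\label{cubic}
If $v$ is not in the outer layer, then
$$q(H,v)\leq r^+(H,v)\sum_{v'}t_{vv'}\,q(H-v,v')+2q(H,v)^3 .$$
\end{lemma}

\begin{proof}
Write $q=q(H,v)$. By \eqref{step},
$$q=r^+\sum_{v'}t_{vv'}q(H-v,v')-r^+\Big(\frac1{r^+}-\frac1{r^-}\Big)m_H^-(v).$$
We have $\frac12\leq r^+\leq1$, and $1/r^+\geq1/r^-$ by Ginibre's inequality. So there is nothing to prove if $m_H^-(v)\geq0$.

Otherwise $|m_H^-(v)|$ and $m_H^+(v)$ are both at most $q$. Put $\alpha'=t'm^+_{H-v}(v')$ and $\alpha''=t''m^+_{H-v}(v'')$, the ghost having magnetization $1$. Then $\alpha'+\alpha''=m_H^+(v)/r^+\leq2q$. By Lemma \ref{replica} i) and the bound $|m^-|\leq m^+$, we get $1/r^+-1/r^-\leq2\alpha'\alpha''\leq2q^2$.
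\end{proof}

\begin{lemma}\label{life}
The paths which start from a given state and avoid the outer layer satisfy $\sum_\gamma\rho'(\gamma)\leq C\zeta^2$.
\end{lemma}

\begin{proof}
Lowering the field to the constant $\zeta^{-3}$ increases the weights. In that field, \eqref{step} gives $m_H=\sum_\gamma\rho(\gamma)\tau_v$, while $m_H\leq C/\zeta$ by \eqref{loc} and \eqref{dss}. The paths which end at a port therefore have total weight at most $C\zeta^2$. Any other path extends one of these, or the trivial path, by at most $2d+1$ edges. Since $\rho'$ decreases under extension, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{screen} completed]
Let $K$ be a large constant. We claim that
\begin{equation}\label{contract}
Q(y)\leq\tfrac12\overline Q,\quad\text{where }\overline Q=\max_{B_{4K\zeta}(y)}Q,\qquad\text{whenever }r-|y|\geq8K\zeta .
\end{equation}
Iterating \eqref{contract}, and using \eqref{Q0} at the end, proves the proposition.

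To prove \eqref{contract}, we stop the expansion at a rate which increases with the distance to $y$. Choose $R=4^J\in[K\zeta,4K\zeta)$. Let $S_0=B_{R/2}(y)$ and
$$S_j=\{z:\ 1-2^{-j}<|z-y|/R\leq1-2^{-j-1}\},\qquad1\leq j\leq J .$$
Set $\mu=16^j/R^2$ on $S_j$, so that $\mu=1$ on $S_J$. At each step we write $q=\mu q+(1-\mu)q$ and apply Lemma \ref{cubic} to the second term. For a state $(H,x)$ at the site $y$, this gives
\begin{equation}\label{stopped}
q(H,x)\leq\overline Q\sum_\gamma\rho'(\gamma)\,w(\gamma)\big(\mu(v)+2\overline Q^2\big),\qquad w(\gamma)=\prod_{z\in\gamma,\ z\neq v}(1-\mu(z)).
\end{equation}
Only paths in $B_R(y)$ contribute. By Lemma \ref{life} and \eqref{Q0}, the terms containing $\overline Q^2$ add up to at most $C/K^2$. For the terms containing $\mu$, Lemma \ref{life} shows that the paths ending in $S_j$ contribute at most $C16^j/K^2$.

We need a second bound when $j$ is large. Let $j\geq2$, $\nu=16^{j-1}/R^2$ and $S=S_0\cup\dots\cup S_{j-2}$. Then $1-\mu\leq1-\nu+\nu\one_S$. Telescoping the product, we find
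$$w(\gamma)\leq(1-\nu)^{|\gamma|}+\nu\sum_{i<|\gamma|:\ \gamma_i\in S}(1-\nu)^{|\gamma|-i-1}.$$
We bound $\rho'$ by its value in zero field, and split the path at $\gamma_i$. In zero field, $(1-\nu)^{|\gamma|}\rho'(\gamma)$ is at most the weight of $\gamma$ when $t_e$ is multiplied by $1-\nu$ on every bond. The couplings of that system are at most $\beta_c-c\nu$. The distance from $S$ to $S_j$ is at least $2^{-j}R=2^{j-2}/\sqrt\nu$, and $\sum_{z\in S}G(y-z)\leq CR^2$. By \eqref{G}, therefore,
$$\sum_{\gamma:\ v\in S_j}\rho'(\gamma)w(\gamma)\mu(v)\leq C\nu\,(1+\nu R^2)\sum_{|z|\geq2^{-j}R}G_{\beta_c-c\nu}(z)\leq C16^je^{-c2^j}.$$
The sum in \eqref{stopped} is thus at most $CK^{-2}+C\sum_j16^j\min(K^{-2},e^{-c2^j})$. This is less than $\frac12$ for $K$ large, which proves \eqref{contract}.
\end{proof}

\section{The interaction of walls}\label{s6}

Differentiate the logarithm of the partition function with respect to the field $h_j$ on the layer $\{x_1=j\}$, and pass to infinite volume by means of \eqref{loc}. We find that the limit \eqref{defI} exists, that $I(0,W)=0$, and that
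\begin{equation}\label{dI}
\frac{\partial I(h,W)}{\partial h_j}=m_{h,W}(j)-m_h(j).
\end{equation}
Both magnetizations are $1-O(e^{-2h_j})$, uniformly in the volume, so that \eqref{dI} may be integrated up to $h_j=\infty$.

The right-hand side of \eqref{dI} is nonnegative if $W$ is a positive field. It is nonpositive if $W$ is a negative field or a cut. In every case the sign of $I(h,W)$ depends only on the type of $W$, and \emph{$|I(h,W)|$ is nondecreasing in $h$}.

\subsection{Proof of Proposition \ref{sandwich}}

By \eqref{dI} and the Markov property, a field added behind a frozen layer does not change $I$. The first inequality then follows from monotonicity.

For the second one, let $4^J\leq\zeta<4^{J+1}$. Starting from $\zeta^{-3}\one_{[-r,r]}$, we raise the field in stages. At stage $j=0,\dots,J-1$, we raise it from $(4^j/\zeta)^3$ to $(4^{j+1}/\zeta)^3$ on the layers $|x_1|\leq2^{-j-1}r$. On these layers Proposition \ref{screen} applies, with radius $2^{-j-1}r$ and length $4^{-j}\zeta$. By \eqref{dI}, the total change of $I$ is at most
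$$C\sum_j2^{-j}r\,(4^j/\zeta)^4\,e^{-c2^jr/\zeta}\leq Cr^{-3}e^{-c'r/\zeta}.$$

Finally we raise the field on the layer $\{x_1=0\}$ to $+\infty$. The derivative \eqref{dI} is now at most $C\min(e^{-c2^{-J}r},e^{-2h_0})$ in absolute value. Since $2^{-J}r\geq\max(\sqrt r,r/\zeta)$, this last stage obeys the same bound. The resulting field is larger than $\infty_0$, and we conclude by monotonicity. \qed

\subsection{Layered profiles}

\begin{lemma}\label{layered}
Proposition \ref{landau} remains true for layered fields and couplings, without restriction on the support. The limit $u=u(x_1)$ is then the unique bounded solution of $-au''+b\kappa u+\lambda u^3=f$ on $\R$.
\end{lemma}

\begin{proof}
By \eqref{loc}, switching off the field outside $B_{Rn}$ changes $nm$ in $B_{Rn/2}$ by at most $C/R$. Hence the solutions given by Proposition \ref{landau} converge locally uniformly as $R\to\infty$, and their limit $u$ is the limit of $nm$. It depends only on $x_1$, solves the equation, and is bounded by \eqref{third}. The absolute value of the difference of two bounded solutions is convex, hence constant. It is then zero, because $\lambda>0$.
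\end{proof}

We write $u_f$ for this solution when $\kappa\equiv\theta$. The next lemma shows that a free wall acts as a Dirichlet condition.

\begin{lemma}\label{free}
Let $\beta=\beta_c-\theta n^{-2}$. Consider a cut at $\ell n+O(1)$, and to its left a layered field $h\geq0$ with profile $f$. Let $\bar f(x)=f(2\ell-x)$. Then $nm\to u_{f-\bar f}$ on $(-\infty,\ell)$.
\end{lemma}

\begin{proof}
Let $\bar h$ be the mirror image of $h$ in the cut, and consider the uncut model with field $h-\bar h$. Flip the spins of the right half and fold it onto the left half. We obtain two copies $\sigma,\sigma'$ of the half-space model with field $h$, coupled by factors $e^{-J\sigma_y\sigma'_y}$ on the last layer, with $J=\beta$. The cut corresponds to $J=0$.

Put $s=\sigma+\sigma'$, and let $(\sigma^1,\sigma^3)$ and $(\sigma^2,\sigma^4)$ be independent copies of $(\sigma,\sigma')$. In the notation \eqref{XYST}, in finite volume,
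$$\partial_J\av{s_x}=-\tfrac12\sum_y\av{s_x;s_y^2}=-\tfrac14\sum_y\av{S_xS_yX_y}.$$
The coupling contributes factors proportional to $\exp(-J(X_y^2+S_y^2)/4)$. These are even in each variable, so the single-site moments remain nonnegative, and $\partial_J\av{s_x}\leq0$. Hence $\liminf nm\geq u_{f-\bar f}$.

Conversely, Griffiths' inequality gives $\limsup nm\leq u^K$, where $u^K$ is the solution with data $f$ and $\kappa=\theta+K\one_{(\ell,\infty)}$. The functions $u^K\geq0$ are uniformly bounded and satisfy $(u^K)''\geq-C$. They are therefore uniformly Lipschitz. Integrating the equation, we also get $K\int_\ell^{\ell+1}u^K\leq C$. As $K\to\infty$, every limit point of $u^K$ on $(-\infty,\ell]$ is thus a bounded solution vanishing at $\ell$. By odd reflection and uniqueness, it is $u_{f-\bar f}$.
\end{proof}

\subsection{Proof of Proposition \ref{soft}}

For $f$ bounded with compact support in $\R$, let
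$$\mathcal W(f)=\max_u\int_\R\big(fu-\tfrac a2u'^2-V(u)\big).$$
The functional is strictly concave, its maximizer is $u_f$, and $\mathcal W$ has derivative $u_f$. Let $f_1=k\one_{[-w,0]}$ and $f_2=\omega k\one_{[\ell,\ell+w]}$. For $\omega=\pm$, formula \eqref{dI} and Lemma \ref{layered} give
\begin{equation}\label{Ik}
n^3I(h,W)\to\int_0^1\!\!\int_\R f_1\,(u_{sf_1+f_2}-u_{sf_1})\,dx\,ds=\mathcal W(f_1+f_2)-\mathcal W(f_1)-\mathcal W(f_2)=:\mathcal I^{k,w}_\omega(\ell).
\end{equation}
For $\omega=0$, Lemma \ref{free} gives in the same way the limit
$$\mathcal I_0^{k,w}(\ell)=\tfrac12\mathcal W(f_1-\bar f_1)-\mathcal W(f_1)=\tfrac12\,\mathcal I_-^{k,w}(2\ell).$$
The behavior as $k\to\infty$ now follows from Lemma \ref{ode} and the identity $\xi_0(s)=\xi_-(2s)$. \qed

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s7}

Let $W_L$ be the field $\omega\infty$ on the layer $\{x_1=L\}$ if $\omega=\pm$, and the cut between the layers $L-1$ and $L$ if $\omega=0$. Set $I_\omega(L)=I(\infty_0,W_L)$.

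\begin{lemma}\label{force}
We have $F_\omega(L)=I_\omega(L+1)-I_\omega(L)$ and $p_+(L)-p_-(L)=I_+(L)-I_-(L)$. Moreover, $F_\omega(L)$ is monotone in $L$.
\end{lemma}

\begin{proof}
Frozen layers and cuts split the slab into independent films. The bracket in \eqref{defI} therefore equals $p_\omega(L)-q_\omega(M+L)+c_M$. Here $c_M$ does not depend on $L$ or $\omega$, and $q_\omega(j)$ is the pressure of a film of $j$ layers with one free wall and one wall of type $\omega$. Since $q_+=q_-$, the second identity follows.

As the bracket converges for both $L$ and $L+1$, the increments $q_\omega(j+1)-q_\omega(j)$ converge. Their limit is $\lim q_\omega(j)/j=p(\beta)$, which gives the first identity.

Finally, $p_\omega(L+1)-p_\omega(L)$ is a constant minus the logarithm, per unit area, of the probability that the first layer of the film of thickness $L+1$ is entirely $+$. This probability is monotone in $L$, by the FKG inequality if $\omega=\pm$ and by Griffiths' inequality if $\omega=0$.
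\end{proof}

\subsection{Proof of Theorem \ref{t2}}

Let $\beta=\beta_c-\theta n^{-2}$, $L=\lfloor\ell n\rfloor$, $0<\delta<\ell/4$ and $K\geq2$. We apply Proposition \ref{sandwich} to the left wall, with $r=\delta n$ and $\zeta=r/K$. If $\omega=\pm$, we then apply it to the right wall, after a reflection and, if needed, a global spin flip. With $k=(K/\delta)^3$, Proposition \ref{soft} gives
$$|\mathcal I_\omega^{k,2\delta}(\ell)|\leq\liminf_n n^3|I_\omega(L)|\leq\limsup_nn^3|I_\omega(L)|\leq|\mathcal I_\omega^{k,2\delta}(\ell')|+C\delta^{-3}e^{-cK},$$
where $\ell'=\ell-2\delta$ if $\omega=\pm$, and $\ell'=\ell-\delta$ if $\omega=0$. We let $K\to\infty$ and then $\delta\to0$. Since $I_\omega$ has the sign of $-\xi_\omega$, we obtain
\begin{equation}\label{Ilim}
n^3I_\omega(\lfloor\ell n\rfloor)\to-\int_\ell^\infty\xi_\omega(s)\,ds\qquad\text{for every }\ell>0 .
\end{equation}
By Lemma \ref{force}, $F_\omega(n)$ lies between the difference quotients of $I_\omega$ over $[(1-\eps)n,n]$ and over $[n,(1+\eps)n]$. As $\xi_\omega$ is continuous, \eqref{Ilim} yields $n^4F_\omega(n)\to\xi_\omega(1)$. \qed

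\subsection{Proofs of Theorem \ref{t1} and Corollary \ref{c1}}

Take $\theta=0$. We have $\int_1^\infty(s^4-1)^{-1/2}ds=\mathbb K/\sqrt2$. Hence \eqref{xi} gives $u_0=2\mathbb K\sqrt{a/\lambda}\,/\ell$ and
$$\xi_+(\ell)=-4\,\mathcal C\ell^{-4},\qquad\xi_-(\ell)=16\,\mathcal C\ell^{-4},\qquad\xi_0(\ell)=\mathcal C\ell^{-4},\qquad\mathcal C=\mathbb K^4a^2/\lambda .$$
This proves Theorem \ref{t1}. Corollary \ref{c1} follows from \eqref{Ilim} and Lemma \ref{force}. \qed

\section*{Appendix A. The critical two-point function}
\renewcommand{\thesection}{A}\setcounter{equation}{0}\setcounter{lemma}{0}

In large dimensions the next lemma is known from the lace expansion \cite{Sa}. We give a proof for all $d\geq5$. It uses the spectral representation in the axial and diagonal directions, as in \cite[Section 5]{ADC}. The same two families of reflections are used by Qiu \cite{Qi} to prove rotational invariance in dimension three.

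\begin{lemma}\label{green}
There exists $a>0$ such that $G_n=n^{d-2}G(\lfloor n\,\cdot\rfloor)$ converges in $L^1_{\rm loc}(\R^d)$ to the Green function of $-a\Delta$.
\end{lemma}

\begin{proof}
Let $\beta<\beta_c$, let $v$ be one of the vectors $e_i$, $e_i\pm e_j$, and let $k\perp v$. Put $g(l)=\sum_{x\cdot v=l}G_\beta(x)e^{ik\cdot x}$. By reflection positivity in the hyperplane $v^\perp$, the matrix $(g(l+l'))_{l,l'\geq0}$ is positive semidefinite. Hence $g(l)=\int z^{|l|}d\mu(z)$ for a positive measure $\mu$ on $(-1,1)$, and
$$\widehat G_\beta(k+sv)=\int\frac{(1-z^2)\,d\mu(z)}{(1-z)^2+2z(1-\cos s)} .$$
Recall the infrared bound $\widehat G_\beta(k)\leq C/\sum_i(1-\cos k_i)$ of \cite{FSS}. For $|k|\leq1$, the part of the integral over $z\leq0$ is at most $\widehat G_\beta(k+\pi v)\leq C$. The part over $z>0$ has the form $\mathcal R(y)=\int(y+t)^{-1}d\varrho(t)$, with $y=1-\cos s$ and $t\geq0$. For such a function, $\mathcal R$ is nonincreasing, $y\mathcal R$ is nondecreasing, and $1/\mathcal R$ is concave by the Cauchy--Schwarz inequality.

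By Helly's theorem, the bounded monotone functions $y\mathcal R(y)$ corresponding to $k=0$ converge along a sequence $\beta\uparrow\beta_c$, and their limits have a limit at $y=0$. We choose $\beta_n$ in this sequence and set $S_n(k)=n^{-2}\widehat G_{\beta_n}(k/n)$. If $\beta_n\to\beta_c$ fast enough, then $s^2S_n(sv)$ tends to a constant independent of $s\neq0$, and replacing $G$ by $G_{\beta_n}$ does not change the distributional limits of $G_n$.

For each $k\neq0$, the vectors $v$ with $|k\cdot v|\geq c|k|$ span $\R^d$. The two monotonicity properties of $\mathcal R$ therefore show that every subsequence of $S_n$ has a further subsequence converging locally uniformly on $\R^d\setminus\{0\}$. The limit $S$ satisfies $S\leq C|k|^{-2}$ and $|\nabla S|\leq CS/|k|$, and it is the Fourier transform of the limit of $G_n$. By \eqref{G} it is not identically zero, hence it is positive.

Let $\psi=1/S$. Then $\psi(sv)=a_v|sv|_2^2$, where $a_v=a$ for axial and $a_v=a'$ for diagonal vectors, and these constants do not depend on the subsequence. For $k\perp v$, the function $\psi(k+sv)$ is concave in $s^2$. By the gradient bound, $\psi(k+sv)/\psi(sv)\to1$ as $s\to\infty$. It follows that
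\begin{equation}\label{mono}
\psi(k+sv)-a_v|k+sv|_2^2\quad\text{is nondecreasing in }|s| .
\end{equation}
Moving from $e_1$ to $e_1+e_2$ gives $a'\geq a$, and moving from $e_1+e_2$ to $2e_1$ gives $a\geq a'$. So $a=a'$.

Put $\varphi=\psi-a|k|_2^2$, and let $k_1\geq k_j\geq0$ for all $j$. By \eqref{mono}, used first along the $e_j$ and then along the $e_1-e_j$,
$$0=\varphi(k_1e_1)\leq\varphi(k)\leq\varphi\big((k_1+\dots+k_d)e_1\big)=0 .$$
Thus $S=1/(a|k|_2^2)$, and $G_n$ converges in the sense of distributions. Since $G$ is nonincreasing in each $|x_i|$ \cite{MMS}, the convergence holds almost everywhere. By \eqref{G} it holds in $L^1_{\rm loc}$.
\end{proof}

\section*{Appendix B. The discrepancy between two soft walls}
\renewcommand{\thesection}{B}\setcounter{equation}{0}\setcounter{lemma}{0}

As functions of $|\xi|$, the two integrals in \eqref{xi} are continuous and strictly decreasing from $+\infty$ to $0$. For the first one, this is seen by substituting $u=u_0s$. Hence $\xi_\pm(\ell)$ are well defined and continuous. Dropping the quadratic term of $V$ in the integrals gives $u_0\leq C/\ell$ and $\xi_-\leq C\ell^{-4}$, so that $\xi_\pm$ are integrable at infinity.

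\begin{lemma}\label{ode}
For $\omega=\pm$, the quantity $\mathcal I_\omega^{k,w}(\ell)$ defined in \eqref{Ik} tends to $-\int_\ell^\infty\xi_\omega$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $u=u_{f_1+f_2}$. Its discrepancy $\xi=\frac a2u'^2-V(u)$ satisfies $\xi'=-(f_1+f_2)u'$. It vanishes to the right of the second wall, because $u$ has finite energy, and it takes a constant value $\xi^k(\ell)$ on $(0,\ell)$. Since $\mathcal W$ has derivative $u$,
$$\frac d{d\ell}\,\mathcal I_\omega^{k,w}(\ell)=\omega k\big(u(\ell+w)-u(\ell)\big)=\int f_2u'=\xi^k(\ell).$$
By \eqref{loc} and \eqref{dI}, $\mathcal I_\omega^{k,w}(\ell)\to0$ as $\ell\to\infty$. Hence $\mathcal I_\omega^{k,w}(\ell)=-\int_\ell^\infty\xi^k$.

The function $u$ is even or odd about $\ell/2$, and it is positive on $(-\infty,\ell/2)$ by the maximum principle. If $\omega=+$, then $\xi^k=-V(u(\ell/2))$. If $\omega=-$, then $u(\ell/2)=0$ and $\xi^k>0$. In both cases
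\begin{equation}\label{finite}
\sqrt{2a}\int_{u(\ell/2)}^{u(0)}\frac{du}{\sqrt{V(u)+\xi^k}}=\ell .
\end{equation}
Comparing with \eqref{xi}, we get $|\xi^k|\leq|\xi_\omega|$.

We claim that $u(0)\to\infty$ as $k\to\infty$. Otherwise $u(0)$, and therefore $u'(0)$, would stay bounded along a subsequence. The equation $au''=V'(u)-k$ on $[-w,0]$ would then make $u$ negative within a distance $O(k^{-1/2})$ to the left of $0$, a contradiction.

It now follows from \eqref{finite} that $\xi^k(\ell)\to\xi_\omega(\ell)$. We conclude by dominated convergence.
\end{proof}

\end{document}
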